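\documentclass[11pt,reqno]{amsproc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\title[Taylor's theorem on Lie groups]{Taylor's Theorem and Idempotent Matrix Measures on Arbitrary Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\h}{\mathfrak h}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
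\newcommand{\rank}{\operatorname{rank}}
\newcommand{\pt}{\mathbin{\widehat\otimes}}

\begin{document}
\begin{abstract}
The classical descriptions of idempotent measures on a nonabelian group
assume positivity, contractivity or centrality. We treat arbitrary complex
matrix-valued idempotents on an arbitrary Lie group $G$. For a Lie
subalgebra $\h$, let $G_\h$ be its normalizer, retopologized so that its
Lie algebra is $\h$. We prove that the inclusions $L^1(G_\h)\subseteq M(G)$
induce an isomorphism
\[
 \bigoplus_{[\h]}K_*\bigl(L^1(G_\h)\bigr)\cong K_*\bigl(M(G)\bigr),
\]
where the sum runs over conjugacy classes of subalgebras. Thus, up to stable
similarity, every idempotent matrix measure is assembled from integrable
data on finitely many Lie subgroups, and every invertible matrix measure
stably factors into such pieces and exponentials. For abelian $G$ this is
the $K$-theoretic form of Taylor's theorem of 1971. The proof combines a
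nonabelian critical point theorem with a vanishing theorem for the
$K$-theory of convolution algebras that uses no characters.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

An idempotent probability measure on a locally compact group is the Haar
measure of a compact subgroup; this is the Kawada--It\^o theorem, first
proved for compact groups in \cite{KawadaIto}. Jabbari \cite{Jabbari}
recently showed that a positive matrix-valued idempotent is an orthogonal
sum of such measures, and noted that his theorem does not classify complex
matrix-valued idempotents.

On abelian groups the problem without positivity is understood. Cohen
\cite{Cohen} settled the scalar case. Taylor \cite{Taylor71,TaylorBook}
then proved that the cohomology of the spectrum of $M(G)$ comes entirely
from the algebras $L^1(G_\tau)$, where $\tau$ runs over the finer locally
compact group topologies on $G$. Degree zero gives Cohen's theorem, degree
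one factors the invertible measures, and the higher degrees govern matrices.

On a nonabelian group no closed formula can be expected. If $\mu$ is
idempotent, so is $\mu+\mu*\nu*(\delta_e-\mu)$ for \emph{every} measure
$\nu$, however singular. All these idempotents are similar to $\mu$. The
real question is therefore whether singular measures produce anything new
up to similarity. We show that, on every Lie group and after stabilization,
\emph{the only singular measures that contribute are those with densities
on cosets of Lie subgroups}.

\subsection*{The classification theorem}
Let $G$ be a real Lie group, with any number of components. For a
subalgebra $\h$ of its Lie algebra, let $H$ be the corresponding connected
Lie subgroup, which need not be closed. Put
\[
 G_\h=\{g\in G:\Ad(g)\h=\h\},
\]
and give this group the Lie structure in which $H$ is the identity
component. For $\h=0$ we obtain $G$ made discrete, and for the full Lie
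algebra we obtain $G$ itself. Each $L^1(G_\h)$ is a closed subalgebra of
$M(G)$. Our main result is Theorem~\ref{thm:main}.

\medskip
\textbf{Classification Theorem.}
\emph{For every Lie group $G$ and $i=0,1$, the inclusions induce an
isomorphism}
\begin{equation}\label{eq:main}
 \bigoplus_{[\h]}K_i\bigl(L^1(G_\h)\bigr)\longrightarrow K_i\bigl(M(G)\bigr),
\end{equation}
\emph{with one summand for each $\Ad(G)$-conjugacy class of Lie subalgebras.}
\medskip

Here is the concrete meaning of the case $i=0$. If $\mu\in M(G,M_n)$ and
$\mu*\mu=\mu$, then for some $m$, and after bordering with zero blocks,
\begin{equation}\label{eq:normalform}
 \mu\oplus I_m\delta_e
 =u*\Bigl(\bigoplus_{j=1}^r(E_j\delta_e+f_j)\Bigr)*u^{-1}.
\end{equation}
In this formula $u$ is an invertible matrix measure, $E_j$ is a constant
projection, $f_j$ is a matrix over $L^1(G_{\h_j})$, and each summand is
idempotent. The classes of the summands form a complete invariant for
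stable similarity (Corollary~\ref{cor:idempotents}). The case $i=1$ extends
Taylor's factorization of invertible measures
(Corollary~\ref{cor:invertibles}).

Some consequences need no stabilization. The lowest-dimensional part of any
idempotent is absolutely continuous on cosets. In particular, on a compact
connected semisimple group, an idempotent measure that vanishes on all
cosets of proper closed subgroups is a trigonometric polynomial
(Theorem~\ref{thm:leading}).

\subsection*{Why the other singular measures do not contribute}
Filter $M(G)$ by the dimension of the cosets that a measure charges. In
each layer, divide out the measures that have densities on cosets. We must
show that the remaining quotient has no $K$-theory.

First we equip each separable piece of this quotient with a \emph{strict
height}. This is a Borel function $v$ such that
\[
 v(xy)\ge\max\{v(x),v(y)\},\qquad v(xy)>\min\{v(x),v(y)\}
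\]
for almost all pairs whose product survives in the quotient. Its existence
comes from a critical point theorem (Theorem~\ref{thm:critical}): if the
second inequality fails for the height that records all ideals, then a Haar
measure on a coset is present.

Next we prove that a strict height forces the $K$-groups to vanish
(Theorem~\ref{thm:vanishing}). If $v$ were additive, multiplication by
$e^{-tv}$ would contract the algebra through homomorphisms. Homotopies of
this kind underlie Taylor's proof, but a height carries only order
information. Instead we work with words whose letters are separated by time
gaps, two letters being multiplied when their gap is zero. From $v$ we build
a \emph{clock}, which charges a cost to each letter. Costs add when letters
merge, and the total cost grows like the elapsed time. The essential feature
is that a change in one gap is spread over many letters. The rows of the
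Jacobian of the costs then have small Euclidean norm, and Hadamard's
inequality makes its large minors exponentially small. This turns
multiplication by $e^{-t\cdot\mathrm{cost}}$ into a path of invertible
operators on a space of differential forms, and finally into a path of
invertible matrices.

\subsection*{Relation to existing work and scope}
The closest antecedent is Taylor's theory \cite{Taylor71,TaylorBook}, which
followed the idempotent theorems of Helson, Rudin and Cohen
\cite{Helson,Rudin,Cohen}. The division of our proof into a homotopy
argument and a critical point theorem is modelled on his. Both of his steps
use the Gelfand spectrum, and both have to be replaced here. His paper
\cite{Taylor69} on noncommutative convolution algebras concerns their
realization on compact semigroups.

On nonabelian groups, Greenleaf \cite{Greenleaf} classified the contractive
idempotents. Rider \cite{Rider}, using a theorem of Ragozin \cite{Ragozin},
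classified the central idempotents on compact connected groups. The positive
matrix case is \cite{Jabbari}. We know of no earlier proof of
\eqref{eq:main} for a nonabelian connected group, even $SU(2)$. Sums of
$K$-groups of stabilizers, of the same shape as \eqref{eq:main}, occur for
semigroup $C^*$-algebras in \cite{CEL}.

Several ingredients are borrowed. Timed words are a truncated
Boardman--Vogt construction \cite{BV}, and forms compatible with faces are
used as in \cite{Dupont}. The nearest analytic precedent is the recent proof
of the $\ell^1$-Bass conjecture \cite{OpenAI}. There a trace is written as
an average of Pfaffians over timed lists, and is made exponentially small by
averaging on many time scales. Section~\ref{sec:clock} follows the same
general strategy, with a different construction. That paper concerns traces
over discrete groups, whereas we need homotopies of invertible matrices over
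algebras of singular measures. Passing from approximate stabilizers to a Lie
group, as in Section~\ref{sec:critical}, is familiar from approximate group
theory \cite{Hrushovski,Machado}. No theorem from these five sources is used
below.

Taylor's theorem covers all locally compact abelian groups, while ours is
restricted to Lie groups. We also do not compute the groups $K_*(L^1(G_\h))$
in general. They are the subject of Bost's conjecture, proved for large
classes of groups by Lafforgue \cite{Lafforgue}. The isomorphism
\eqref{eq:main} is independent of that conjecture.

Section~\ref{sec:setting} fixes conventions.
Sections~\ref{sec:clock} and~\ref{sec:vanishing} prove the vanishing theorem,
and Section~\ref{sec:critical}, which is independent of them, proves the
critical point theorem. The classification and its consequences occupy the
last two sections.

\section{Setting and conventions}\label{sec:setting}

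We write $M(G)$ for the convolution algebra of finite complex Radon measures,
$M(G,M_n)=M_n(M(G))$, and $B^+$ for the unitization of a Banach algebra $B$.
Two idempotent matrices over a unital algebra are \emph{stably similar} if
they become similar after adjoining the same identity block and suitable
zero blocks. This is equivalent to equality of their classes in $K_0$.

We use the following standard properties of the topological $K$-theory of
Banach algebras \cite[Chs.~III--IV]{Blackadar}.
\begin{enumerate}
\item[(K1)] A closed ideal gives a six-term exact sequence.
\item[(K2)] If a directed union of closed subalgebras $B_\iota$ is dense in
$B$, then $K_*(B)=\varinjlim K_*(B_\iota)$.
\item[(K3)] The corner inclusion $B\to M_n(B)$ is an isomorphism on $K_*$.
\item[(K4)] The Bott map $K_0(B)\to K_1(C(\T,B))$ is injective. It sends
$[p]-[p_0]$, where $p_0$ is the scalar part of the idempotent
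$p\in M_n(B^+)$, to $[(zp+1-p)(z^{-1}p_0+1-p_0)]$.
\end{enumerate}

A \emph{$k$-coset} in a Lie group is a set $C=gH$, where $H$ is a connected
Lie subgroup of dimension $k$. It is $\sigma$-compact and carries a Haar
measure $m_C$. Its left and right translates are again $k$-cosets. The
intersection of two connected Lie subgroups $H,H'$ is isomorphic to a closed
subgroup of the second-countable group $H\times H'$, and has Lie algebra
$\h\cap\h'$. Hence, if a $k$-coset $C$ is not contained in a coset $C'$, then
$C\cap C'$ is a countable union of cosets of dimension less than $k$. In
particular it is $m_C$-null.

\begin{definition}
Let $G$ be locally compact and second countable. A probability measure
$\lambda$ on $G$ is \emph{admissible} if $\lambda*\lambda\ll\lambda$, so that
$L^1(\lambda)$ is a closed subalgebra of $M(G)$. We write $\lambda^J$ for the
product measure on $G^J$.
\begin{enumerate}
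\item[(a)] A Borel set $Z$ is an \emph{ideal set} if $xy\in Z$ for
$\lambda^2$-almost every $(x,y)$ with $x\in Z$ or $y\in Z$.
\item[(b)] A Borel set $E$ is \emph{critical} if every ideal set contains
$E$ or is disjoint from $E$, up to a null set, and
$\lambda^2\{(x,y)\in E\times E:xy\in E\}>0$.
\item[(c)] A \emph{height} is a Borel function $v:G\to[0,\infty]$ with
$v(xy)\ge\max\{v(x),v(y)\}$ almost everywhere. It is \emph{strict} if
\[
 \lambda^2\{(x,y):v(x)=v(y)=v(xy)<\infty\}=0.
\]
Its algebra is the quotient $A_v=L^1(\lambda)/L^1(\lambda|_{\{v=\infty\}})$.
\end{enumerate}
\end{definition}

These notions depend only on the measure class of $\lambda$.

\begin{lemma}\label{lem:dichotomy}
Let $\lambda$ be admissible and let $Z$ be an ideal set. If $G\setminus Z$
contains no critical set, there is a strict height $v$ with
$\{v=\infty\}=Z$.
\end{lemma}
\begin{proof}
Since $L^1(\lambda)$ is separable, there is a sequence $(Z_j)$ of ideal sets
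that is dense in measure among all ideal sets. Put $v=\infty$ on $Z$ and
$v=\sum_j3^{-j}\one_{Z_j}$ elsewhere. This is a height. Each $\one_{Z_j}$ is
constant on each finite level set of $v$. By density, the indicator of every
ideal set is almost everywhere constant there.

If two independent variables are equal, their common value is almost surely
one of the countably many atoms of their law. So if $v$ were not strict, one
of its finite level sets would be critical.
\end{proof}

\begin{lemma}\label{lem:noidempotent}
If $v$ is a strict height, then $M_n(A_v)$ has no nonzero idempotent.
\end{lemma}
\begin{proof}
Let $\mu$ be an idempotent. For $\theta<\infty$, the number
$|\mu|(\{v\le\theta\})$ is the norm of the image of $\mu$ modulo the ideal of
measures carried by $\{v>\theta\}$. It is therefore $0$ or at least $1$, and
it is right-continuous in $\theta$. If $\mu\ne0$, there is a least $\theta$
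at which it is nonzero. The corresponding image of $\mu$ is carried by
$\{v=\theta\}$, so its square is zero by strictness. This is a contradiction.
\end{proof}

\section{A clock on timed words}\label{sec:clock}

In this section and the next, $\lambda$ is admissible and $v$ is a strict
height. For letters $s_1,\dots,s_J\in G$ put
\[
 v(i,j)=v(s_{i+1}\cdots s_j)\qquad(0\le i<j\le J).
\]
Expectations refer to independent letters of law $\lambda$. Products over
disjoint intervals are independent, with laws absolutely continuous with
respect to $\lambda$. Hence, almost surely, $v(i,j)$ is nondecreasing in the
interval $(i,j]$, and
\begin{equation}\label{eq:notriangle}
 v(h,i)=v(i,j)=v(h,j)<\infty\quad\text{holds for no }h<i<j.
\end{equation}

We first show that a long segment nearly always has greater height than an
adjacent short one.

\begin{lemma}\label{lem:overtake}
Let $\ell\ge1$ be an integer and $\Theta\ge1$. Every sufficiently large
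integer $\ell'$ has the following property. If $\beta$ is the number of
$i\in[\ell,J-\ell']$ with $v(i,i+\ell')\le v(i-\ell,i)$, then
\[
 \E\bigl[\one_{\{v(0,J)<\infty\}}\Theta^\beta\bigr]=O(2^J)\qquad(J\to\infty).
\]
The same holds for the reflected condition $v(i-\ell',i)\le v(i,i+\ell)$.
\end{lemma}
\begin{proof}
Put $Y_i=v(i-\ell,i)$ and $M=\lfloor\ell'/\ell\rfloor$. Along a residue class
modulo $\ell$ the $Y_i$ are independent and identically distributed. Divide
each class into runs of $M$ consecutive members, the last run being possibly
shorter.

Suppose $v(0,J)<\infty$, and let $i_1<\dots<i_q$ be the indices counted by
$\beta$ in one run. For $a<b$ we have
\[
 Y_{i_b}\le v(i_a,i_b)\le v(i_a,i_a+\ell')\le Y_{i_a}.
\]
If $Y_{i_a}=Y_{i_{a+2}}$, then the triple $i_a<i_{a+1}<i_{a+2}$ violates
\eqref{eq:notriangle}. Thus $Y_{i_1}>Y_{i_3}>\cdots$, and $q\le2\Lambda$,
where $\Lambda$ is the greatest length of a strictly decreasing subsequence
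of the $Y_i$ in the run.

Any given $p$ of these variables are strictly decreasing with probability at
most $1/p!$. So for $y\ge1$,
\[
 \E\,y^\Lambda\le\sum_{p\ge0}\binom Mp\frac{y^p}{p!}
 \le\sum_{p\ge0}\frac{(yM)^p}{(p!)^2}\le e^{2\sqrt{yM}}.
\]
Each class has at most $J/M+1$ runs, and they are independent. H\"older's
inequality over the $\ell$ classes, with $y=\Theta^{2\ell}$, bounds the
expectation in the lemma by $\exp\bigl(2\Theta^\ell\sqrt M\,(J/M+1)\bigr)$.
This is $O(2^J)$ once $M$ is large. The reflected statement follows by
symmetry.
\end{proof}

A \emph{block} is a symbol $[s]$ or $[s,r,s']$, with $s,s'\in G$ and
$r\in[0,1]$. A \emph{word} is a finite sequence of blocks. If its letters
are $s_1,\dots,s_J$, the \emph{gap} $r_i$ between $s_i$ and $s_{i+1}$ is the
variable $r$ when these letters share a block, and is $1$ otherwise. The
words of $m$ blocks form $2^m$ \emph{cells} of the form
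$G^{m+k}\times[0,1]^k$. We use the \emph{face identifications}
\begin{equation}\label{eq:faces}
 [s,0,s']\sim[ss'],\qquad [s,1,s']\sim[s][s'].
\end{equation}
A function or form on words of $n$ blocks is evaluated on a longer word by
keeping only the last $n$ blocks. The exterior derivative $d$ acts in the
variable gaps, and ``almost everywhere'' always refers to the letters. We
write $v(w)$ for the height of the product of all letters of $w$.

\begin{proposition}[The clock]\label{prop:clock}
Let $T,\eps>0$. There are an integer $n$ and a real function $c(z;\mathsf b)$
of a word $z$ of $n$ blocks and a block $\mathsf b$ with the following
properties.
\begin{enumerate}
\item[(a)] On each cell, $c$ is one of finitely many smooth functions of the
gaps, selected by a Borel function of the letters.
\item[(b)] Almost everywhere, $c$ respects \eqref{eq:faces} in $z$, and
\[
 c(z;[s,0,s'])=c(z;[ss']),\qquad
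 c(z;[s,1,s'])=c(z;[s])+c(z[s];[s']).
\]
\item[(c)] For $w=\mathsf b_1\cdots\mathsf b_m$ put
$c^p=c(z\mathsf b_1\cdots\mathsf b_{p-1};\mathsf b_p)$ and
$c(z;w)=\sum_pc^p$. On each cell of words $zw$ there is a function $\Phi$ of
the letters of $w$ such that
\[
 \E\bigl[\one_{\{v(w)<\infty\}}\Phi^2\bigr]\le C4^m,
\]
with $C$ independent of $m$ and of the cell. Almost everywhere, for all
gaps, all $t\in[0,T]$, $k\ge0$ and $p_1<\dots<p_k$, every coefficient of
\[
 e^{-tc(z;w)}\,dc^{p_1}\wedge\dots\wedge dc^{p_k}
\]
has modulus at most $\eps^ke^{-tm}\Phi$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Construction.} Fix an integer $N\ge(500/\eps)^2$. Put
$\sigma=T+432/\eps$ and $\Theta=e^{4N\sigma}$. Choose integers
\[
 1=L_0<\ell_1<L_1<\dots<\ell_N<L_N=L,\qquad L_\nu\ge12\ell_\nu,
\]
successively, so that Lemma~\ref{lem:overtake} holds for this $\Theta$ with
$(\ell,\ell')=(L_{\nu-1},\ell_\nu)$ and with $(\ell,\ell')=(12\ell_\nu,L_\nu)$.

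Take smooth functions $\psi,\chi:\R\to[0,1]$ as follows. The function $\psi$
is supported in $[1,5]$, equals $1$ on $[2,4]$, and has $|\psi'|\le2$. The
function $\chi$ equals $1$ on $(-\infty,L]$, vanishes on $[2L,\infty)$, and
has $|\chi'|\le2/L$.

In any word, let $|i,j|=r_{i+1}+\dots+r_{j-1}$ be the duration of
$s_{i+1}\cdots s_j$. At least one of any two consecutive gaps is $1$, so
\begin{equation}\label{eq:duration}
 \tfrac12(j-i-2)\le|i,j|<j-i.
\end{equation}
For $1\le h<i$, let $\phi(h,i)$ be the least $j>i$ with $v(i,j)>v(h,i)$, if
there is one. The \emph{cost} of the letter $s_j$ is
\begin{equation}\label{eq:cost}
 c_j=\sum_{\nu=1}^N\ \sum_{(h,i):\,\phi(h,i)=j}
 \frac{r_hr_i}{N\ell_\nu}\,\psi\Bigl(\frac{|h,i|}{\ell_\nu}\Bigr)\chi(|i,j|).
\end{equation}
By \eqref{eq:duration}, the term $(\nu,h,i)$ vanishes identically in the gaps
unless
\begin{equation}\label{eq:range}
 \ell_\nu<i-h\le12\ell_\nu,\qquad j-i\le4L+2.
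\end{equation}
With $n=10L$, the cost of a letter therefore depends only on its own block
and the preceding $n$ blocks. Let $c(z;\mathsf b)$ be the total cost of the
letters of $\mathsf b$ in the word $z\mathsf b$.

Property (a) is clear. The second identification in \eqref{eq:faces} changes
neither letters nor gaps. For the first, suppose $r_g=0$ and merge
$s_g,s_{g+1}$. The terms with $h=g$ or $i=g$ vanish. For the remaining
terms all durations are unchanged. By monotonicity, $\phi(h,i)$ lies in
$\{g,g+1\}$ before merging exactly when it is the merged letter afterwards,
and otherwise it designates the same letter. This proves (b).

\emph{Good gaps.} Call a gap $i$ of $zw$ \emph{good} if more than $L$
letters of $w$ lie on each side of it and, for every $\nu$,
\[
 v(i,i+L_{\nu-1})<v(i-\ell_\nu,i),\qquad v(i-12\ell_\nu,i)<v(i,i+L_\nu).
\]
Let $\beta$ be the number of the other, \emph{bad}, gaps. On a given cell it
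depends only on the letters of $w$, of which there are at most $2m$. At most
$2n+2L+2$ gaps are bad because of their position.
Lemma~\ref{lem:overtake} and H\"older's inequality over the $2N$ conditions
give
\begin{equation}\label{eq:badmoment}
 \E\bigl[\one_{\{v(w)<\infty\}}e^{2\sigma\beta}\bigr]=O(4^m).
\end{equation}
If $i$ is good and $\ell_\nu<i-h\le12\ell_\nu$, monotonicity yields
\begin{equation}\label{eq:crossing}
 L_{\nu-1}<\phi(h,i)-i\le L_\nu.
\end{equation}
In particular the factor $\chi$ in the term $(\nu,h,i)$ equals $1$.

\emph{Total cost.} Let $i$ be good. Since $|h-1,i|=|h,i|+r_h$, the sum of
$r_h$ over those $h$ with $2\ell_\nu\le|h,i|\le4\ell_\nu$ is at least
$2\ell_\nu-1\ge\ell_\nu$. So the terms with this $i$ contribute at least
$r_i$ to $c(z;w)$. There are $m-1$ unit gaps between the blocks of $w$, and
all terms are nonnegative. Hence
\begin{equation}\label{eq:total}
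 c(z;w)\ge m-1-\beta.
\end{equation}

\emph{Derivatives.} For a variable gap $r_g$, consider the row
$(\partial c^p/\partial r_g)_{1\le p\le m}$. Split it into two parts,
according to whether $i$ is good or bad in \eqref{eq:cost}.

A term with $i$ good depends on $r_g$ only if $h\le g\le i$. Fix $\nu$ and
write $\ell=\ell_\nu$. At most $24\ell$ terms have $g\in\{h,i\}$, and their
derivatives are at most $1/(N\ell)$ in modulus. At most $144\ell^2$ terms
have $h<g<i$, and their derivatives are at most $2/(N\ell^2)$. Thus scale
$\nu$ contributes a vector of $\ell^1$-norm at most $312/N$. By
\eqref{eq:crossing}, it contributes only to letters with
$L_{\nu-1}<j-g\le2L_\nu$, so each block receives contributions from at most
two scales. The good part of the row therefore has $\ell^1$-norm at most
$312$ and $\ell^\infty$-norm at most $624/N$. Its Euclidean norm is at most
$500/\sqrt N\le\eps$.

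For an arbitrary term of scale $\nu$, \eqref{eq:range} shows that the moduli
of all its partial derivatives sum to at most $(2+24+10)/(N\ell)$. The three
summands come from $r_hr_i$, from $\psi$ and from $\chi$. Each $i$ occurs in
at most $12\ell$ terms of this scale. So if $b_g$ is the $\ell^1$-norm of the
bad part of row $g$, then $\sum_gb_g\le432\beta$.

The coefficients of $dc^{p_1}\wedge\dots\wedge dc^{p_k}$ are $k\times k$
minors of the matrix with these rows. By Hadamard's inequality each is at
most a product of $k$ factors $\eps+b_g$ with distinct $g$, hence at most
$\eps^ke^{432\beta/\eps}$. Together with \eqref{eq:total} and
\eqref{eq:badmoment}, this proves (c) with $\Phi=e^{T+\sigma\beta}$.
\end{proof}

\section{The vanishing theorem}\label{sec:vanishing}

\begin{theorem}\label{thm:vanishing}
Let $\lambda$ be an admissible measure on a second-countable locally compact
group, and let $v$ be a strict height. Then $K_0(A_v)=K_1(A_v)=0$.
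\end{theorem}

Let $D$ be a unital Banach algebra, and form the projective tensor products
$A=A_v\pt D$ and $\widetilde A=A_v^+\pt D$. It suffices to prove that
\begin{equation}\label{eq:goal}
 a,b\in A,\quad a+b=ab=ba\quad\Longrightarrow\quad[1-b]=0\text{ in }K_1(A).
\end{equation}
The hypothesis says that $1-a$ is the inverse of $1-b$. Taking $D=M_q$ gives
$K_1(A_v)=0$. Taking $D=M_q(C(\T))$ gives $K_1(A_v\pt C(\T))=0$. The Bott
map in (K4) factors through this last group, so $K_0(A_v)=0$.

\textbf{Outline of the argument.}
We let $a$ and $b$ act, with weight $e^{-tc}$, on forms over the words of $n$
blocks. The relation $a+b=ab$ then holds up to a chain homotopy and an error
containing $dc$. Proposition~\ref{prop:clock} controls long products of these
errors and gives a path of invertible operators. Since only $n$ blocks are
remembered, long products are limits of finite-rank operators. This brings
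the path back to matrices over $A$.

\subsection{The operators}
Represent $a,b$ by $D$-valued densities with respect to $\lambda$. After
replacing $\lambda$ by an equivalent probability measure, we may assume
$\|a(s)\|,\|b(s)\|\le C_0$ for some $C_0\ge1$. Put
\begin{equation}\label{eq:constants}
 C_1=2C_0^2,\qquad T=\log(40C_1),\qquad \eps=(100\,TC_1^4)^{-1},
\end{equation}
and take $n$ and $c$ from Proposition~\ref{prop:clock}. Constants denoted by
$C$ may depend on all these choices.

Let $\oint:L^1(\lambda^J;\widetilde A)\to A$ be the contraction determined by
\[
 \oint f_1(s_1)\cdots f_J(s_J)\,\xi=(f_1\lambda)\cdots(f_J\lambda)\,\xi
 \qquad(f_j\in L^1(\lambda),\ \xi\in\widetilde A).
\]
Informally, $\oint F=\int\delta_{s_1\cdots s_J}*F\,d\lambda^J$. This map is
right $\widetilde A$-linear and left $D$-linear, and it can be computed one
variable at a time. It annihilates functions carried by
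$\{v(s_1\cdots s_J)=\infty\}$. If $F$ is integrable for both $\lambda$ and
$\lambda*\lambda$, then
\begin{equation}\label{eq:relation}
 \oint a(s)b(s')F(ss')=\oint\bigl(a(s)+b(s)\bigr)F(s).
\end{equation}
Indeed, for $F=\one_S\,\xi$ this is the identity $ab=a+b$ restricted to $S$
and multiplied by $\xi$, and such functions span a dense subspace. The same
formula holds with $a$ and $b$ interchanged.

Let $X$ be the space of $\widetilde A$-valued differential forms $\omega(z)$
in the gaps, on the words $z$ of $n$ blocks, subject to two conditions.
\begin{enumerate}
\item[(i)] On each cell, the coefficients of $\omega$ and of its
distributional derivative $d\omega$ lie in
$L^2\bigl(\lambda^{n+k};C([0,1]^k,\widetilde A)\bigr)$.
\item[(ii)] Almost everywhere, the pullback of $\omega$ to a face $r=0$ or
$r=1$ equals $\omega$ evaluated on the word given by \eqref{eq:faces}.
\end{enumerate}
Let $\|\omega\|_0$ be the sum of the norms of all coefficients on all cells,
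and put $\|\omega\|=\|\omega\|_0+\|d\omega\|_0$.

A continuous form on a cube with continuous exterior derivative is a uniform
limit of smooth forms whose derivatives also converge uniformly: dilate
slightly and mollify. So Stokes' formula applies, and $d$ commutes with
pullback to faces. Condition (ii) is closed because
$\lambda*\lambda\ll\lambda$. Thus $X$ is a Banach right $\widetilde A$-module,
graded in degrees $0,\dots,n$, on which $d$ is bounded. Let $X_\C$ be the
analogous space of scalar forms. It is separable and contains the constant
function $\one$.

For $0\le t\le T$ define
\begin{align*}
 (P_a\omega)(z)&=\oint a(s)\,e^{-tc(z;[s])}\,\omega(z[s]),\\
 (Q_{ab}\omega)(z)&=\oint a(s)b(s')\int_{r}e^{-tc(z;[s,r,s'])}\,
 \omega(z[s,r,s']).
\end{align*}
Here $\int_r$ is integration over the fibre $[0,1]$, with the sign for which
$d\int_r\eta+\int_rd\eta=\eta|_{r=1}-\eta|_{r=0}$. Define $P_b$ and $Q_{ba}$
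in the same way. A dot over one of these four operators means that
$-t\,dc\,\wedge$ is inserted before $\omega$. We call the resulting eight
operators \emph{generators}. The degrees of $P,\dot P,Q,\dot Q$ are
$0,1,-1,0$.

Write $\partial S=dS-(-1)^{\deg S}Sd$. Stokes' formula,
Proposition~\ref{prop:clock}(b) and \eqref{eq:relation} give
\begin{equation}\label{eq:commutators}
\begin{aligned}
 \partial P_a&=\dot P_a,&\qquad
 \partial Q_{ab}&=P_aP_b-P_a-P_b-\dot Q_{ab},\\
 \partial\dot P_a&=0,&
 \partial\dot Q_{ab}&=\dot P_aP_b+P_a\dot P_b-\dot P_a-\dot P_b,
\end{aligned}
\end{equation}
and likewise with $a,b$ interchanged. The second line follows from the first
because $d^2=0$. The generators preserve (ii). They are bounded for
$\|\cdot\|_0$ and norm-continuous in $t$, since $c$ and $dc$ are bounded. By
\eqref{eq:commutators}, they are therefore bounded module maps on $X$ that
depend norm-continuously on $t$.

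Let $\mathcal K$ be the norm closure of the finite sums of maps
$\omega\mapsto\zeta\,l(\omega)$, where $\zeta\in X$ and $l:X\to A$ is a
bounded module map. It is an ideal in the algebra of bounded module maps. We
use the same notation for direct summands of $X\oplus X$.

\begin{lemma}\label{lem:products}
Let $W$ be a product of $m\ge n$ generators, of which $k$ are dotted. Then
$W\in\mathcal K$ and
\begin{equation}\label{eq:productbound}
 \|W\|\le C\,m\,C_1^m\,(T\eps)^k\,e^{-tm}.
\end{equation}
If $t=0$, the range of $W$ consists of constant functions with values in $A$.
\end{lemma}
\begin{proof}
Let $p_1,\dots,p_k$ be the dotted positions. Since $m\ge n$, we have
$\omega(zw)=\omega(w)$ for words $w$ of $m$ blocks. Hence
\begin{equation}\label{eq:kernel}
 (W\omega)(z)=\pm t^k\oint\gamma(w)\int e^{-tc(z;w)}\,
 dc^{p_1}\wedge\dots\wedge dc^{p_k}\wedge\omega(w).
\end{equation}
Here $w$ runs over one cell, the inner integral is over its variable gaps,
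and $\gamma(w)$ is a product of at most $2m$ values of $a$ and $b$. Only
words with $v(w)<\infty$ contribute. Proposition~\ref{prop:clock}(c) and the
Cauchy--Schwarz inequality give
\[
 \|W\omega\|_0\le C\,C_0^{2m}\,2^m(T\eps)^ke^{-tm}\|\omega\|_0.
\]
By \eqref{eq:commutators}, $\partial W$ is a signed sum of at most $4m$
products. Each has length $m$ or $m+1$ and at least $k$ dots. Since
$dW=\partial W\pm Wd$ and $T\eps\le1$, we obtain \eqref{eq:productbound}.

Write $\omega(w)=\sum_I\omega_I(w)\,dr_I$. Then \eqref{eq:kernel} becomes a
finite sum
\[
 W\omega=\sum_I\oint\int F_I(w)\,\gamma(w)\,\omega_I(w)\,dr,
\]
where $F_I(w)$ is a scalar form in $z$. By
Proposition~\ref{prop:clock}(a) and (b), $F_I$ is a bounded measurable map
into the separable space $X_\C$. For fixed $m$, the operator defined by this
formula has norm at most a constant times $\sum_I\|F_I\|_{L^2(X_\C)}$, again
by Cauchy--Schwarz. Approximating each $F_I$ by simple functions shows that
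$W\in\mathcal K$. At $t=0$ the dotted generators vanish, and
\eqref{eq:kernel} is a $0$-form independent of $z$.
\end{proof}

\subsection{The path of invertible operators}
On $X\oplus X$ put
\[
 \mathcal T_t=\begin{pmatrix}d-Q_{ab}&1-P_a\\1-P_b&-d+Q_{ba}\end{pmatrix},
 \qquad
 \mathcal T=\begin{pmatrix}d&1\\1&-d\end{pmatrix}.
\]
Then $\mathcal T^2=1$ and $\mathcal T\mathcal T_t=1-B_t$, where
\begin{equation}\label{eq:B}
 B_t=\begin{pmatrix}dQ_{ab}+P_b&dP_a-Q_{ba}\\
 Q_{ab}-dP_b&P_a+dQ_{ba}\end{pmatrix}.
\end{equation}
Both $\mathcal T_t$ and $\mathcal T$ interchange the summands
$\mathcal E=X^{\rm even}\oplus X^{\rm odd}$ and
$X^{\rm odd}\oplus X^{\rm even}$. From now on $B_t$ is restricted to
$\mathcal E$, and $\one$ also denotes $(\one,0)\in\mathcal E$.

\begin{lemma}\label{lem:path}
The operators $B_t$ have the following properties.
\begin{enumerate}
\item[(a)] $1-B_t$ is invertible for $0\le t\le T$.
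\item[(b)] $B_t^n\in\mathcal K$, and $B_T$ has spectral radius at most $1/2$.
\item[(c)] $B_0\one=\one b$, and the range of $B_0^n$ lies in $\one A$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Multiplying out and using \eqref{eq:commutators}, we find
$\mathcal T_t^2=1+R$ with
\begin{align*}
 R_{11}&=Q_{ab}^2+\dot Q_{ab},&
 R_{12}&=-\dot P_a-Q_{ab}(1-P_a)+(1-P_a)Q_{ba},\\
 R_{22}&=Q_{ba}^2+\dot Q_{ba},&
 R_{21}&=\dot P_b-(1-P_b)Q_{ab}+Q_{ba}(1-P_b).
\end{align*}
Each row contains seven products of length $1$ or $2$, and every one of them
contains a dot or a $Q$. An entry of $R^j$ is thus a signed sum of at most
$7^j$ products, with lengths between $j$ and $2j$.

Suppose such a product has $k$ dots and $q$ factors of type $Q$ or $\dot Q$.
Then $k+q\ge j$. Its degree is $k-q$, so it vanishes unless $q-k\le n$.
Every nonzero product therefore has $k\ge(j-n)/2$. By \eqref{eq:productbound}
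and \eqref{eq:constants}, the spectral radius of $R$ is at most
\[
 7C_1^2(T\eps)^{1/2}=7/10.
\]
Hence $\mathcal T_t$ is invertible, and so is $1-B_t$.

(b) By \eqref{eq:B}, an entry of $B_t^j$ is a signed sum of at most $4^j$
expressions $W_0\,dW_1\cdots dW_q$. Here the $W_i$ are products of generators
of total length $j$, and only $W_0$ may be empty. For $q\ge1$, the relation
$d^2=0$ gives
\[
 W_0\,dW_1\cdots dW_q
 =W_0(\partial W_1)\cdots(\partial W_{q-1})(\partial W_q\pm W_qd).
\]
Since $4p+1\le5^p$, the entry is a signed sum of at most $20^j$ operators $W$
or $Wd$, where $W$ has length between $j$ and $2j$. Now apply
Lemma~\ref{lem:products}, noting that $C_1e^{-T}=1/40$.

(c) At $t=0$ we have $Q_{ab}\one=0$ and $P_b\one=\one b$, so
$B_0\one=\one b$. The second assertion follows from the expansion in (b) and
the last part of Lemma~\ref{lem:products}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
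We prove \eqref{eq:goal}. Extend the path by $B_t=(T+1-t)B_T$ for
$T\le t\le T+1$. By Lemma~\ref{lem:path}, $1-B_t$ is invertible and
$B_t^n\in\mathcal K$ on the whole interval. The entire function
\[
 f(x)=(1-x)\exp\Bigl(\sum_{j=1}^{n-1}x^j/j\Bigr)
\]
satisfies $f(x)=1+O(x^n)$ at the origin. So $f(B_t)=1+\Gamma_t$ is a
continuous path of invertible operators with $\Gamma_t\in\mathcal K$ and
$\Gamma_{T+1}=0$. By Lemma~\ref{lem:path}(c), $\Gamma_0=\one\,l(\cdot)$ for a
bounded module map $l:\mathcal E\to A$, and $1+l(\one)=f(b)$.

Invertibility is an open condition. We may therefore replace $\Gamma_t$ by a
piecewise linear path with the same endpoints, whose vertices are finite
sums of maps $\zeta\,l'(\cdot)$. List the vectors that occur as
$\zeta_1=\one,\zeta_2,\dots,\zeta_p$, and let
$\mathsf Z:\widetilde A^p\to\mathcal E$ send $(\xi_i)$ to $\sum\zeta_i\xi_i$.
Then $\Gamma_t=\mathsf Z\mathsf L_t$ for a continuous path of module maps
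$\mathsf L_t:\mathcal E\to A^p$, with $\mathsf L_0=(l,0,\dots,0)$ and
$\mathsf L_{T+1}=0$.

The matrix $1+\mathsf L_t\mathsf Z\in1+M_p(A)$ is invertible, with inverse
$1-\mathsf L_t(1+\Gamma_t)^{-1}\mathsf Z$. At $t=T+1$ it is the identity. At
$t=0$ it is upper triangular with diagonal $(f(b),1,\dots,1)$. Thus
$[f(b)]=0$ in $K_1(A)$. Since $f(b)$ is $1-b$ times an exponential,
$[1-b]=0$.
\end{proof}

\section{Critical sets and Haar measures}\label{sec:critical}

\begin{theorem}[Critical point theorem]\label{thm:critical}
Let $\lambda$ be an admissible measure on a second-countable Lie group $G$,
and let $E$ be a critical set. Then there is a coset $C$ of a connected Lie
subgroup such that $\lambda|_E$ is not singular to $m_C$.
\end{theorem}

Fix a left-invariant Riemannian metric, and let $B_\delta$ be the closed ball
of radius $\delta$ about $e$. Right translation by $y$ is bi-Lipschitz, with
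constants that are bounded for $y$ in compact sets. We use Besicovitch's
differentiation theorem, which holds on Riemannian manifolds
\cite[\S\S2.8--2.9]{Federer}. For finite positive measures $\nu,\nu'$, it
says that $\nu'(xB_\delta)/\nu(xB_\delta)$ converges $\nu$-almost everywhere,
as $\delta\to0$, to the density of the absolutely continuous part of $\nu'$.

\begin{proof}
Put $f_\delta(x)=\lambda(xB_\delta)$ for $0<\delta\le1$; this is positive
$\lambda$-almost everywhere. A family of real random variables is called
\emph{tight} if it is uniformly bounded in probability.

\emph{Step 1: the families $f_\delta(xy)/f_\delta(y)$ and
$f_\delta(xy)/f_\delta(x)$ are tight for $\lambda^2$.}
A ball of radius $R\delta$ is covered by $C_R$ Borel sets of diameter at most
$\delta$, and the $\lambda$-integral of $1/f_\delta$ over each of them is at
most $1$. By Fubini's theorem, every probability measure $\nu$ satisfies
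\[
 \int\frac{\nu(xB_{R\delta})}{f_\delta(x)}\,d\lambda(x)\le C_R.
\]
For fixed $x$, apply this in the variable $y$ to
$f_\delta(xy)=(\delta_{x^{-1}}*\lambda)(yB_\delta)$. For fixed $y$, apply it
to $f_\delta(xy)\le(\lambda*\delta_{y^{-1}})(xB_{R\delta})$, where
$R=\|\Ad y\|$. Restricting $y$ to a compact set of large measure proves the
claim.

\emph{Step 2: if $\alpha_\delta$ is a median of $f_\delta$ on $E$, then the
family $\log(f_\delta/\alpha_\delta)$ is tight on $E$.}
Suppose not. Then we can choose a sequence
$Y_j=\log(f_{\delta_j}/\alpha_{\delta_j})$ whose laws under $\lambda$ and
under $\lambda|_E$ converge weakly on $[-\infty,\infty]$, the second limit
having an atom at an endpoint. By the choice of medians, this atom has mass
at most $\lambda(E)/2$. Let $\theta_j$ tend to that endpoint sufficiently
slowly. Then $|Y_j-\theta_j|\to\infty$ in $\lambda$-probability, and the sets
$S_j=\{Y_j>\theta_j\}$ satisfy
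\[
 \lambda(S_j\cap E)\longrightarrow\gamma\lambda(E),\qquad0<\gamma<1.
\]

If $xy\in S_j$ and $x\notin S_j$, then $Y_j(xy)-Y_j(x)\ge|Y_j(x)-\theta_j|$.
By Step 1 the probability of this event tends to zero, and the same holds
with $y$ in place of $x$. Pass to a subsequence along which $\one_{S_j}$
converges weak-$*$ in $L^\infty(\lambda)$ to a function $h$, with
$0\le h\le1$. Since $\lambda*\lambda\ll\lambda$, we obtain
\[
 h(xy)\le h(x)h(y)\qquad\lambda^2\text{-almost everywhere}.
\]
Each set $\{h\le\theta\}$ is therefore an ideal set. As $E$ is critical, $h$
is almost everywhere constant on $E$, with value $\gamma$. The set
$\Omega=\{(x,y)\in E\times E:xy\in E\}$ has positive measure, so
$\gamma\le\gamma^2$. This is a contradiction.

\emph{Step 3: approximate stabilizers.}
Let $\Delta(x,y)=\limsup_jf_{1/j}(xy)/f_{1/j}(y)$. For every $x$, this is
almost everywhere a limit, and $\Delta(x,\cdot)\lambda$ is the absolutely
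continuous part of $\delta_{x^{-1}}*\lambda$. On $\Omega$ the laws of $y$ and
$xy$ are absolutely continuous with respect to $\lambda|_E$. Step 2 thus
gives $\Delta>0$ almost everywhere on $\Omega$. Put
\[
 p_x=\min\{1,\Delta(x,\cdot)\}\,\lambda|_E,\qquad
 q_x=\delta_x*p_x\le\lambda.
\]
These are weakly measurable, hence measurable, maps into the separable space
$L^1(\lambda)$. Moreover $p_x\ne0$ on a subset of $E$ of positive measure.

Choose $x_0\in E$ with $p_{x_0}\ne0$ such that $(p_{x_0},q_{x_0})$ lies in
the support of the image of $\lambda|_E$ under $x\mapsto(p_x,q_x)$. Set
\[
 \sigma=p_{x_0}/\|p_{x_0}\|,\qquad
 U_\eta=\{g\in G:\|\delta_g*\sigma-\sigma\|\le\eta\}.
\]
The sets $U_\eta$ are closed and symmetric, and
$U_\eta U_{\eta'}\subseteq U_{\eta+\eta'}$. From
\[
 \|\delta_x*p_{x_0}-\delta_{x_0}*p_{x_0}\|
 \le\|p_x-p_{x_0}\|+\|q_x-q_{x_0}\|
\]
we conclude that
\begin{equation}\label{eq:charged}
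 \lambda(E\cap x_0U_\eta)>0\qquad(\eta>0).
\end{equation}

\emph{Step 4: packing estimates.}
Let $N_\delta(S)$ be the largest size of a subset of $S$ whose points are
more than $\delta$ apart. We claim that $U_1$ is compact and that
\begin{equation}\label{eq:packing}
 c_\eta/\alpha_\delta\le N_\delta(U_\eta)\le N_\delta(U_1)\le c'/\alpha_\delta
 \qquad(0<\eta\le1),
\end{equation}
with positive constants independent of $\delta$.

By Step 2 there is $K$ such that, for each $\delta$, we have
$f_\delta\le K\alpha_\delta$ on a part of $E\cap x_0U_\eta$ having at least
half its measure. The $\delta$-balls about a maximal separated subset of that
part cover it. With \eqref{eq:charged}, this gives the lower bound.

For the upper bound, choose a compact set $F$ and a constant $K$ such that
$F_\delta=\{y\in F:f_\delta(y)\ge\alpha_\delta/K\}$ has
$\sigma(F_\delta)\ge7/8$ for all $\delta$. If $g\in U_1$, then
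$\sigma(g^{-1}F_\delta)\ge3/8$, and so $\sigma(F\cap g^{-1}F_\delta)\ge1/4$.
In particular $U_1\subseteq FF^{-1}$ is compact. Let $g_1,\dots,g_M\in U_1$
be more than $\delta$ apart. Some $y\in F$ has $g_iy\in F_\delta$ for at
least $M/4$ indices $i$. The points $g_iy$ are separated by a fixed multiple
of $\delta$, so the balls $g_iyB_\delta$ have bounded overlap. Summing their
$\lambda$-measures bounds $M\alpha_\delta$.

\emph{Step 5: the Lie subgroup.}
Let $\eta\le1/2$. Suppose $g_1,\dots,g_M\in U_{1/2}$ and the measures
$\delta_{g_i}*\sigma$ are more than $2\eta$ apart in norm. The sets
$g_iU_\eta$ are then disjoint compact subsets of $U_1$. Taking $\delta$
smaller than their mutual distances, \eqref{eq:packing} gives
$M\le c'/c_\eta$. Hence $\{\delta_g*\sigma:g\in U_{1/2}\}$ is totally bounded
in norm. The map $g\mapsto\delta_g*\sigma$ is weak-$*$ continuous, so it is
norm-continuous on $U_{1/2}$.

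Choose a symmetric open neighbourhood $O$ of $e$ with
$\Sigma=O\cap U_{1/2}\subseteq U_{1/4}$. Then $\Sigma$ is closed in $O$, and
$xy^{-1}\in\Sigma$ whenever $x,y\in\Sigma$ and $xy^{-1}\in O$. The local form
of Cartan's closed subgroup theorem
\cite[Ch.~III, \S8.2, Theorem~2]{Bourbaki} says that such a set is a local
Lie subgroup. So there are a connected Lie subgroup $H$, of dimension $k$
say, and an embedded open $k$-disc $V\subseteq H$ that is a neighbourhood of
$e$ in $U_{1/2}$.

For $g\in U_{1/4}$ we have $g^{-1}U_{1/4}\subseteq U_{1/2}$, so $gV$ contains
a neighbourhood of $g$ in $U_{1/4}$. By compactness and \eqref{eq:charged},
some left translate $V'$ of $V$ has $\lambda(E\cap V')>0$. Also
$N_\delta(V)$ is at least a constant times $\delta^{-k}$, so
\eqref{eq:packing} gives $\alpha_\delta=O(\delta^k)$.

Let $m$ be Haar measure on the coset containing $V'$, restricted to $V'$; we
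may take $V$ small enough that $m$ is finite. Let $\nu$ be the part of
$\lambda|_{E\cap V'}$ singular to $m$. Every $x\in V'$ satisfies
$\liminf_{\delta\to0}\delta^{-k}m(xB_\delta)>0$, whereas
$m(xB_\delta)/\nu(xB_\delta)\to0$ for $\nu$-almost every $x$. Therefore
$f_\delta/\alpha_\delta\to\infty$ $\nu$-almost everywhere. Step 2 forces
$\nu=0$, so $\lambda|_{E\cap V'}\ll m$.
\end{proof}

\section{The classification on arbitrary Lie groups}\label{sec:main}

Let $G$ be any Lie group. Define
\begin{align*}
 \mathcal I_k&=\{\mu\in M(G):|\mu|(C)=0\text{ for every coset $C$ of
 dimension less than }k\},\\
 \mathcal J_k&=\{\mu\in\mathcal I_k:\mu|_C\ll m_C
 \text{ for every $k$-coset }C\}.
\end{align*}
Both are closed subspaces, and both contain every measure absolutely
continuous with respect to one of their members. By Fubini's theorem
$\mathcal I_k$ is a two-sided ideal of $M(G)$. We have
$\mathcal I_{k+1}\subseteq\mathcal J_k\subseteq\mathcal I_k$,
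$\mathcal I_0=M(G)$ and $\mathcal I_{\dim G+1}=0$. If $\dim\h=k$, then
$L^1(G_\h)\subseteq\mathcal J_k$.

\begin{lemma}\label{lem:morita}
The space $\mathcal J_k$ is an ideal of $\mathcal I_k$, and the inclusions
induce an isomorphism
\[
 \bigoplus_{[\h]:\,\dim\h=k}K_*\bigl(L^1(G_\h)\bigr)
 \longrightarrow K_*(\mathcal J_k/\mathcal I_{k+1}).
\]
\end{lemma}
\begin{proof}
The intersection of two distinct $k$-cosets is null for every measure in
$\mathcal I_k$. Hence $\mathcal I_k/\mathcal I_{k+1}$ is the $\ell^1$-sum,
over all $k$-cosets $C$, of the spaces $M_C$ of measures in $\mathcal I_k$
carried by $C$.

Let $\mu\in M_{gH}$ and $\nu\in M_{H'g'}$ be positive. If $H=H'$, then
$\mu*\nu\in M_{gHg'}$, and this product is absolutely continuous on its coset
when either factor is. If $H\ne H'$, we claim that
$\mu*\nu\in\mathcal I_{k+1}$. Suppose that a $k$-coset $C$ has
\[
 (\mu*\nu)(C)=\int\mu(Cy^{-1})\,d\nu(y)>0.
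\]
The integrand vanishes unless $Cy^{-1}=gH$, that is, unless $g^{-1}C=Hy$.
So $g^{-1}C$ is a right coset of $H$ with positive $\nu$-measure. It must
equal $H'g'$, which gives $H=H'$. This proves the claim, and it follows that
$\mathcal J_k$ is an ideal of $\mathcal I_k$.

Fix $\h$ of dimension $k$. List the distinct conjugates of $H$ as
$g_iHg_i^{-1}$, $i\in\mathcal O$, with one $g_i$ equal to $e$. Every coset of
one of these groups is uniquely of the form $g_iCg_j^{-1}$, where $C$ is a
component of $G_\h$. By the preceding paragraph,
\[
 (f_{ij})\longmapsto\sum_{i,j}\delta_{g_i}*f_{ij}*\delta_{g_j^{-1}}
\]
is an isometric homomorphism from
$\ell^1(\mathcal O\times\mathcal O;L^1(G_\h))$, with matrix multiplication,
into $\mathcal J_k/\mathcal I_{k+1}$. The latter algebra is the $\ell^1$-direct
sum of these images over all classes $[\h]$. Finite sums of finite matrices
are dense in it, so (K2) and (K3) complete the proof.
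\end{proof}

\begin{lemma}\label{lem:singular}
The algebra $\mathcal I_k/\mathcal J_k$ has zero $K$-groups, and there is no
nonzero idempotent matrix over it.
\end{lemma}
\begin{proof}
For a probability measure $\mu\in\mathcal I_k$, the measure
$\lambda=\sum_{j\ge1}2^{-j}\mu^{*j}$ belongs to $\mathcal I_k$. It is carried
by a second-countable open subgroup, on which it is admissible. Thus
$\mathcal I_k$ is the directed union of its subalgebras $L^1(\lambda)$ with
$\lambda$ admissible.

For such a $\lambda$ there is a Borel set $Z$ with
$L^1(\lambda)\cap\mathcal J_k=L^1(\lambda|_Z)$, and $Z$ is an ideal set by
Lemma~\ref{lem:morita}. Suppose its complement contains a critical set.
Theorem~\ref{thm:critical} gives a nonzero positive measure
$\nu\le\lambda|_{G\setminus Z}$ that is absolutely continuous on some coset.
That coset has dimension at least $k$, because $\nu\in\mathcal I_k$. Hence
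$\nu\in\mathcal J_k$, contrary to the choice of $Z$.

By Lemma~\ref{lem:dichotomy}, the image of $L^1(\lambda)$ in
$\mathcal I_k/\mathcal J_k$ is therefore $A_v$ for a strict height $v$. The
identification is isometric, since both quotient norms measure the part
carried by $G\setminus Z$. Apply Theorem~\ref{thm:vanishing}, (K2) and
Lemma~\ref{lem:noidempotent}.
\end{proof}

\begin{theorem}[Taylor's theorem for Lie groups]\label{thm:main}
Let $G$ be a Lie group. For every $k\ge0$ and $i=0,1$, the inclusions induce
an isomorphism
\[
 \bigoplus_{[\h]:\,\dim\h\ge k}K_i\bigl(L^1(G_\h)\bigr)
 \longrightarrow K_i(\mathcal I_k).
\]
For $k=0$ this is \eqref{eq:main}.
\end{theorem}
\begin{proof}
By Lemmas~\ref{lem:morita} and~\ref{lem:singular} and (K1), the composite
\[
 \bigoplus_{[\h]:\,\dim\h=k}K_*\bigl(L^1(G_\h)\bigr)
 \longrightarrow K_*(\mathcal I_k)
 \longrightarrow K_*(\mathcal I_k/\mathcal I_{k+1})
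\]
is an isomorphism in both degrees. So the boundary maps for the ideal
$\mathcal I_{k+1}\subseteq\mathcal I_k$ vanish, and the first arrow splits
the resulting short exact sequences. The theorem follows by descending
induction from $\mathcal I_{\dim G+1}=0$.
\end{proof}

\section{Idempotent and invertible matrix measures}\label{sec:applications}

\begin{corollary}\label{cor:idempotents}
Let $\mu$ be an idempotent matrix measure on a Lie group $G$. Then $\mu$ has
a representation \eqref{eq:normalform} in which the $\h_j$ are pairwise
nonconjugate and $m=\sum_j\rank E_j$. Once a representative of each conjugacy
class of subalgebras is fixed, the classes
\[
 [E_j\delta_e+f_j]-[E_j\delta_e]\in K_0\bigl(L^1(G_{\h_j})\bigr)
\]
are determined by $\mu$, with the value $0$ for subalgebras not listed. Two
idempotents are stably similar if and only if all these classes agree.
\end{corollary}
\begin{proof}
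Surjectivity of \eqref{eq:main} gives
$[\mu]=\sum_j([\mu_j]-[E_j\delta_e])$, with idempotents
$\mu_j=E_j\delta_e+f_j$ of the required form and $r\ge1$. Hence
$\mu\oplus I_m\delta_e$ and $\bigoplus_j\mu_j$ are stably similar. Absorb the
additional identity block into $\mu_1$ and $E_1$. The remaining statements
express the injectivity of \eqref{eq:main}.
\end{proof}

\begin{remark}
The Haar measure of a compact subgroup $K$ with Lie algebra $\mathfrak k$
belongs to $L^1(G_{\mathfrak k})$. The positive idempotents
$\sum_jm_{K_j}\otimes E_j$ of \cite{Jabbari} are thus of the type occurring in
\eqref{eq:normalform}, and have class $\sum_j(\rank E_j)[m_{K_j}]$.
\end{remark}

\begin{corollary}\label{cor:invertibles}
Let $u$ be an invertible matrix measure on a Lie group $G$. For some $m$,
\[
 u\oplus I_m\delta_e=u_1*\dots*u_r*\exp\nu_1*\dots*\exp\nu_q,
\]
where the $\nu_i$ are matrix measures, the $u_j$ are invertible matrices over
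$L^1(G_{\h_j})^+$, and the $\h_j$ are pairwise nonconjugate. The classes
$[u_j]\in K_1(L^1(G_{\h_j}))$ are determined by $u$. They all vanish if and
only if some $u\oplus I_m\delta_e$ is a product of exponentials.
\end{corollary}
\begin{proof}
This is \eqref{eq:main} for $i=1$, since the identity component of the
invertible group of a Banach algebra is generated by exponentials.
\end{proof}

The next result describes the idempotent itself, without stabilization.

\begin{theorem}\label{thm:leading}
Let $\mu\ne0$ be an idempotent matrix measure on a Lie group $G$, and let $k$
be the least dimension of a coset charged by $|\mu|$. Then $\mu|_C\ll m_C$ for
every $k$-coset $C$. In particular, if $G$ is compact, connected and
semisimple, and $|\mu|$ vanishes on all cosets of proper closed subgroups,
then $\mu$ is a matrix of trigonometric polynomials.
\end{theorem}
\begin{proof}
The entries of $\mu$ lie in $\mathcal I_k$, hence in $\mathcal J_k$ by
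Lemma~\ref{lem:singular}. This proves the first assertion.

For the second, a dense connected Lie subgroup has an ideal as its Lie
algebra. In a compact semisimple group, ideals correspond to closed
subgroups. So every proper connected Lie subgroup lies in a proper closed
one, and the hypothesis gives $k=\dim G$. Thus $\mu\in L^1(G,M_n)$. Its
Fourier coefficients are idempotents whose norms tend to zero, so only
finitely many are nonzero.
\end{proof}

Finally we make the classification explicit for the continuous measures on
$SU(2)$. Part (b) may be compared with Helson's theorem \cite{Helson}, by
which an idempotent on the circle differs by a trigonometric polynomial from
an idempotent on a finite subgroup.

\begin{corollary}\label{cor:su2}
Let $G=SU(2)$, let $N$ be the normalizer of a maximal torus, and let $M_c(G)$
be the ideal of measures without atoms. Write $R(\cdot)$ for the additive
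group of the representation ring.
\begin{enumerate}
\item[(a)] $K_0(M_c(G))\cong R(N)\oplus R(G)$ and $K_1(M_c(G))=0$.
\item[(b)] Every idempotent matrix measure without atoms is stably similar to
an idempotent $f+p$. Here $f$ is an idempotent matrix of trigonometric
polynomials on $N$, and $p$ is a matrix of trigonometric polynomials on $G$.
\item[(c)] After adjoining an identity block, every invertible matrix measure
is the product of its discrete part and finitely many exponentials.
\end{enumerate}
\end{corollary}
\begin{proof}
(a) We have $M_c(G)=\mathcal I_1$. There are two classes of nonzero
subalgebras, with $G_\h=N$ and $G_\h=G$. For a compact group $K$, the
trigonometric polynomials form a dense directed union of finite sums of
matrix algebras. So $K_0(L^1(K))=R(K)$ and $K_1(L^1(K))=0$, and
Theorem~\ref{thm:main} applies.

(b) Let $\mu$ be the idempotent. By Lemma~\ref{lem:singular} it is a matrix
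over $\mathcal J_1$. By the proof of Lemma~\ref{lem:morita}, finite matrices
of trigonometric polynomials on $N$ are dense in $\mathcal J_1/\mathcal I_2$.
The image of $\mu$ is therefore equivalent to an idempotent matrix $f$ of such
polynomials. Bordering with zeros, we may take $f$ and $\mu$ of the same size.

The class $[\mu]-[f]$ comes from $K_0(\mathcal I_2)=R(G)$. Hence $\pi(\mu)$
and $\pi(f)$ have the same rank for all but finitely many irreducible
representations $\pi$. Let $z$ be the sum of the minimal central idempotents
of the exceptional $\pi$, and put $p=z*(\mu-f)$. Then $f+p$ is idempotent.
The class $[\mu]-[f+p]$ comes from $R(G)$ and has rank zero in every $\pi$, so
it is zero.

(c) The discrete part $u_d$ of an invertible $u$ is invertible, and
$u_d^{-1}*u$ defines a class in $K_1(M_c(G))=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Blackadar}
B.~Blackadar, \emph{$K$-Theory for Operator Algebras}, 2nd ed.,
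Cambridge University Press, 1998.

\bibitem{BV}
J.~M.~Boardman and R.~M.~Vogt, \emph{Homotopy Invariant Algebraic Structures
on Topological Spaces}, Lecture Notes in Mathematics \textbf{347}, Springer,
1973.

\bibitem{Bourbaki}
N.~Bourbaki, \emph{Lie Groups and Lie Algebras, Chapters 1--3}, Springer, 1989.

\bibitem{Cohen}
P.~J.~Cohen, On a conjecture of Littlewood and idempotent measures,
\emph{Amer. J. Math.} \textbf{82} (1960), 191--212.

\bibitem{CEL}
J.~Cuntz, S.~Echterhoff and X.~Li, On the $K$-theory of crossed products by
automorphic semigroup actions, \emph{Q. J. Math.} \textbf{64} (2013),
747--784; arXiv:1205.5412.

\bibitem{Dupont}
J.~L.~Dupont, Simplicial de Rham cohomology and characteristic classes of flat
bundles, \emph{Topology} \textbf{15} (1976), 233--245.

\bibitem{Federer}
H.~Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{Greenleaf}
F.~P.~Greenleaf, Norm decreasing homomorphisms of group algebras,
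\emph{Pacific J. Math.} \textbf{15} (1965), 1187--1219.

\bibitem{Helson}
H.~Helson, Note on harmonic functions,
\emph{Proc. Amer. Math. Soc.} \textbf{4} (1953), 686--691.

\bibitem{Hrushovski}
E.~Hrushovski, Stable group theory and approximate subgroups,
\emph{J. Amer. Math. Soc.} \textbf{25} (2012), 189--243.

\bibitem{Jabbari}
A.~Jabbari, The matrix Kawada--It\^o theorem and harmonic rigidity on locally
compact groups, arXiv preprint, November 2026.

\bibitem{KawadaIto}
Y.~Kawada and K.~It\^o, On the probability distribution on a compact group I,
\emph{Proc. Phys.-Math. Soc. Japan} \textbf{22} (1940), 977--998.

\bibitem{Lafforgue}
V.~Lafforgue, $K$-th\'eorie bivariante pour les alg\`ebres de Banach et
conjecture de Baum--Connes, \emph{Invent. Math.} \textbf{149} (2002), 1--95.

\bibitem{Machado}
S.~Machado, Closed approximate subgroups: compactness, amenability and
approximate lattices, arXiv:2011.01829.

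\bibitem{OpenAI}
OpenAI, The $\ell^1$-Bass conjecture for discrete groups, preprint,
October 2026, \url{https://github.com/openai/math}.

\bibitem{Ragozin}
D.~L.~Ragozin, Central measures on compact simple Lie groups,
\emph{J. Funct. Anal.} \textbf{10} (1972), 212--229.

\bibitem{Rider}
D.~Rider, Central idempotent measures on compact groups,
\emph{Trans. Amer. Math. Soc.} \textbf{186} (1973), 459--479.

\bibitem{Rudin}
W.~Rudin, Idempotent measures on abelian groups,
\emph{Pacific J. Math.} \textbf{9} (1959), 195--209.

\bibitem{Taylor69}
J.~L.~Taylor, Noncommutative convolution measure algebras,
\emph{Pacific J. Math.} \textbf{31} (1969), 809--826.

\bibitem{Taylor71}
J.~L.~Taylor, The cohomology of the spectrum of a measure algebra,
\emph{Acta Math.} \textbf{126} (1971), 195--225.

\bibitem{TaylorBook}
J.~L.~Taylor, \emph{Measure Algebras}, CBMS Regional Conference Series in
Mathematics \textbf{16}, American Mathematical Society, 1973.

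\end{thebibliography}
\end{document}
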